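\documentclass[10pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{parskip}
\usepackage[authoryear,round]{natbib}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}

\newcommand{\E}{\mathbb{E}}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\GFT}{\mathrm{GFT}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cS}{\mathcal{S}}
\DeclareMathOperator{\med}{median}
\DeclareMathOperator{\Var}{Var}

\title{Distribution-Free Efficiency Guarantees for Double Auctions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Many exchanges collect sealed bids from buyers and sellers and clear them at a single price. Traders in such a market have a reason to misreport their values, so some beneficial trades do not happen. Classical results show that the loss vanishes in large markets, but they require the value distributions to be regular. We show that no regularity is needed. For the $k$-double auction with single-unit traders and arbitrary independent private values, we consider every Bayes--Nash equilibrium in which buyers do not bid above their values and sellers do not ask below theirs. If the expected trading volume is $r$, the equilibrium realizes at least a $1-55/r$ fraction of the first-best gains from trade. The rate $1/r$ is optimal for every pricing parameter $k$. If values lie in $[0,1]$ and trade occurs with positive probability, the total expected loss is less than $8$, whatever the number of traders. One consequence is that the volume of a single auction gives a confidence bound on the efficiency of the market.
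\end{abstract}

\section{Introduction}

The call market is one of the simplest ways to organize trade. Buyers submit bids, sellers submit asks, and everyone who trades does so at a price where the reported demand and supply cross. Stock exchanges open and close the day with versions of this rule. The operator needs no knowledge of the traders' values, and it neither adds nor removes money. However, a trader who sets the price can move it in her favor by misreporting. With one buyer and one seller, inefficiency is in general unavoidable \citep{ms83}. The case for the call market therefore rests on the claim that competition makes the inefficiency small.

There are two established ways to study such a claim. The literature on large double auctions proves convergence to efficiency when the value distributions are sufficiently regular: their densities are bounded above and below \citep{rsw94}, or their aggregate has no gaps or atoms in the limit \citep{cs06}. The resulting rates are fast, but their constants depend on distributions that the operator does not know. The literature on the price of anarchy seeks bounds that hold for all distributions \citep{rst17}. Its large-market results for auctions concern total welfare in one-sided markets, and they rely on exogenous noise in supply or participation \citep{filrs16,ct16}. This leaves a basic question open: does an active call market realize nearly all of the gains from trade, \emph{whatever} the distributions of the values?

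In this work, we answer the question for single-unit traders with independent private values, and we determine the exact rate. The worst-case fraction of the gains from trade that is lost has order $1/r$, where $r$ is the expected volume. The distributions may differ across traders, and they may have atoms, gaps and unbounded support. The equilibrium may be mixed and asymmetric. The proof does not solve for the equilibrium. It uses the fact that a buyer who declines to raise her bid reveals an upper bound on her value, and it adds up these bounds over the order book.

\subsection*{Overview of our approach}

We measure a bid by its \emph{position}, the expected number of bids that rank above it. A buyer who moves forward by two positions passes at least one other bid on average. She gains if this turns a loss into a win, and she pays more only if she was already setting the price. Independence lets us compare the probabilities of these two events with no assumption on the distributions. It follows that the amount by which she shades her bid, weighted by her probability of losing, is at most a constant times the change in price over those two positions.

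Each unit interval of positions contains one bid in expectation, so these price changes telescope. The \emph{total} shading of the losing buyers near the clearing price is thus bounded by a constant times a single price range. That range is in turn bounded by a constant times the available gains per trade. Separate arguments handle the traders who bid far from the clearing price.

\section{Efficiency Guarantees from Equilibrium Bids}

\subsection{Setting}

There is a set $\cB$ of $n\ge1$ buyers and a set $\cS$ of $m\ge1$ sellers. Each seller owns one unit of a good, and each buyer wants one unit. Trader $i$ privately knows her value $v_i\in\mathbb{R}$ for a unit. The values are independent and have finite means. For a fixed $k\in[0,1]$, the market runs as follows.

\begin{center}
\fbox{\begin{minipage}{5.9in}
\textbf{The $k$-Double Auction}
\begin{enumerate}
\item Each trader $i$, buyer or seller, submits a bid $b_i\in\mathbb{R}$.
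\item The $m+n$ bids are ranked from highest to lowest. The top $m$ traders are the \emph{winners}, and the others are the \emph{losers}.
\item The price is $p=kH+(1-k)L$, where $H$ is the lowest winning bid and $L$ is the highest losing bid.
\item Each winning buyer buys a unit at price $p$, and each losing seller sells her unit at price $p$.
\end{enumerate}
\end{minipage}}
\end{center}

The winners are thus the traders who end up holding a unit. A trading buyer has payoff $v_i-p$, a trading seller has payoff $p-v_i$, and everyone else has payoff zero. Ties go to the trader with the higher priority $\tau_i$. The priorities are drawn independently, after the bids, from arbitrary atomless distributions. This covers uniform tie-breaking, any fixed order, and the rule that favors buyers so as to maximize volume.

By an \emph{equilibrium} we mean a Bayes--Nash equilibrium, in pure or independently mixed strategies, in which $b_i\le v_i$ for buyers and $b_i\ge v_i$ for sellers. This standard restriction excludes only bids that can never do better than the truthful one.

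Let $Q$ be the number of units traded. The expected gains from trade and their first-best level are
\[
\GFT=\E\Big[\sum_{i\text{ wins}}v_i-\sum_{j\in\cS}v_j\Big],
\qquad
\OPT=\E\Big[\max_{|J|=m}\sum_{i\in J}v_i-\sum_{j\in\cS}v_j\Big].
\]
In every equilibrium, $0\le\GFT\le\OPT$.

\subsection{Volume and efficiency}

The number of traders alone cannot guarantee efficiency. If values lie in $[0,1]$, it is an equilibrium for all buyers to bid $0$ and all sellers to bid $1$. Our main result says that the volume is enough.

\begin{theorem}[Distribution-free bound on the relative loss]\label{thm:main}
For every $k\in[0,1]$, every equilibrium with expected volume $r=\E Q>0$ satisfies
\[
\GFT\ge\Big(1-\frac{55}{r}\Big)\OPT .
\]
\end{theorem}

The proofs are in Appendix~\ref{app:proofs}. Note that $r$ counts trades without regard to their worth. One might fear that a market could carry out many nearly worthless trades while the valuable ones fail. The theorem rules this out. It also implies the same guarantee for total welfare when values are nonnegative.

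\subsection{Markets with little trade}

When values are bounded, we can drop the requirement that volume be large. Any positive probability of trade suffices.

\begin{theorem}[Distribution-free bound on the total loss]\label{thm:additive}
Suppose that all values lie in $[0,1]$. For every $k\in[0,1]$, every equilibrium with $P(Q\ge1)>0$ satisfies
\[
\OPT-\GFT\le 4+\frac{2e}{e-1}<8 .
\]
\end{theorem}

A market with bounded values therefore either shuts down completely or loses no more than a constant number of trades could be worth. In particular, along any sequence of such markets with $\OPT\to\infty$, all equilibria with trade are asymptotically efficient.

\subsection{A matching example}\label{sec:example}

Fix an integer $\ell\ge1$. There are $\ell$ buyers with value $2$ and $\ell$ sellers with value $-1$, all of whom bid truthfully. There is also one marginal buyer and one marginal seller. For independent $u,w$ uniform on $[0,1]$, their values are
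\[
(1+k)u\qquad\text{and}\qquad w-(1-k)(1-w),
\]
and they bid $u$ and $w$, respectively. These are the linear strategies of \citet{cs83}, restricted to the types that trade.

\begin{theorem}[The rate is optimal]\label{thm:lower}
For every $k\in[0,1]$ and $\ell\ge1$, these strategies form an equilibrium with $r=\ell+1/2$ and
\[
\OPT-\GFT\ge\frac{2}{27}\ge\frac{\OPT}{54\,r}.
\]
\end{theorem}

After rescaling the values to $[0,1]$, the loss is at least $2/81$ for every $\ell$. Both upper bounds are thus tight up to their constants, which we have not optimized.

\section{Implications for Call Markets}

An operator who wants to know how well a market works cannot observe the values of those who did not trade. It can observe the volume. Because the volume is unlikely to be large by chance, our bound gives a confidence statement that requires no estimate of the value distributions.

\begin{corollary}[A confidence bound from one auction]\label{cor:conf}
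Fix $\alpha\in(0,1)$. In every equilibrium, with probability at least $1-\alpha$, either $Q\le\log(2/\alpha)$ or
\[
\OPT-\GFT\le\frac{50}{\big(\sqrt Q-\sqrt{\log(2/\alpha)}\big)^2}\,\OPT .
\]
\end{corollary}

Table~\ref{tab:bounds} gives numerical values. Since the benchmark is the first best, the entries also bound the improvement in efficiency available from any other trading mechanism, including one designed with full knowledge of the distributions. The bounds are conditional on the model. They do not apply to a participant who controls many orders, or to traders who learn about a common value from the price.

\begin{table}[ht]
\centering\small
\begin{tabular}{|r|r|r|}
\hline
Volume & Loss bound if this is $r$ & 95\% loss bound if this is $Q$\\
\hline\hline
500 & 11\% & 12\%\\
1,000 & 5.5\% & 5.7\%\\
10,000 & 0.55\% & 0.52\%\\
100,000 & 0.055\% & 0.051\%\\
\hline
\end{tabular}
\caption{Upper bounds on the fraction of the first-best gains from trade that is lost, from Theorem~\ref{thm:main} and Corollary~\ref{cor:conf}.}
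\label{tab:bounds}
\end{table}

\section{Related Work}

The $k$-double auction was studied by \citet{cs83} for two traders and by \citet{w85} for many. The closest results to ours are those on its rate of convergence. Building on \citet{sw89}, \citet{rsw94} prove a relative loss of $O(1/n^2)$ in symmetric equilibria with trade. They assume comparable numbers of buyers and sellers, with values that are identically distributed on each side and have densities bounded above and below. \citet{sw02} show that this rate is worst-case optimal among mechanisms. \citet{cs06} allow asymmetry, multiple units and limited dependence, and obtain $O(1/n^{2-\epsilon})$ under assumptions that exclude asymptotic gaps and atoms. Those results give a faster rate on a class of regular distributions. Ours holds for all distributions, where Theorem~\ref{thm:lower} shows that the faster rate fails. Our starting point is the trade-off between winning more often and moving the price, which comes from this literature: Lemma~\ref{lem:rp} is a finite-difference form of the first-order condition of \citet{rsw94}. For the existence of equilibria with trade, which we do not address, see \citet{js05} and \citet{fms07}.

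Adding up best-response inequalities to obtain a guarantee for all equilibria is the standard method in work on the price of anarchy; see \citet{st13} and \citet{rst17}. \citet{filrs16} and \citet{ct16} prove that certain one-sided auctions approach efficiency in large markets with uncertain participation or supply. We assume no such noise. Indeed, one of the cases our proof must handle is that in which the clearing price is nearly deterministic. \citet{hns17} derive welfare guarantees from observed bids, and Corollary~\ref{cor:conf} is in the same spirit.

A different line of work changes the mechanism. The trade reduction mechanism of \citet{m92} makes truthful bidding dominant and gives up at most the least valuable efficient trade. It does so by allowing different prices for buyers and sellers, with the operator keeping the difference. Our results show that the single-price market, once it is active, has a guarantee of the same order in expectation, and leaves all of the gains with the traders.

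\section{Discussion}

We have shown that the efficiency of an active call market does not depend on regularity of the value distributions. Independence, by contrast, cannot simply be removed. If every trader's value reveals a common state, the traders can play the equilibrium of Section~\ref{sec:example} in one state and refuse to trade in another where the gains are far larger. It would be interesting to know how much dependence can be allowed, whether similar bounds hold for traders who exchange a bounded number of units, and what the sharp constant in Theorem~\ref{thm:main} is.

\newpage
\appendix
\section{Proofs and Supporting Results}\label{app:proofs}

Fix an equilibrium. Write $N=m+n$ and $\gamma=e/(e-1)<1.6$. We use Lemma~\ref{lem:pb} on sums of independent Bernoulli variables, which is proved in Appendix~\ref{app:pb}.

\subsection{Positions}

Order pairs $(b,\tau)$ lexicographically, and let $\mu(b,\tau)=\sum_jP\big((b_j,\tau_j)>(b,\tau)\big)$. The \emph{position} of trader $i$ is $\rho_i=\mu(b_i,\tau_i)$. Define the nonincreasing function
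\[
q(s)=\inf\Big\{z:\sum_jP(b_j>z)\le s\Big\},\qquad 0<s<N.
\]
Since priorities are atomless, the position of a uniformly chosen trader, divided by $N$, is the randomized upper-tail probability transform of her bid. Hence
\begin{equation}\label{eq:uniform}
\sum_iP(\rho_i<s)=s\quad\text{for }0\le s\le N,\qquad b_i=q(\rho_i)\quad\text{almost surely}.
\end{equation}
The positions are independent and atomless, so they are almost surely distinct. The winners are the traders with the $m$ smallest positions. Let $T<T'$ be the $m$th and $(m+1)$th smallest positions, so that $H=q(T)$ and $L=q(T')$.

Define the counts
\[
W(s)=\#\{i:\rho_i<s\},\qquad D(s)=\#\{i\in\cB:\rho_i<s\},\qquad S(s)=\#\{j\in\cS:\rho_j>s\}.
\]
A subscript $-i$ means that trader $i$ is left out. For each $s$ we have $W(s)=m+D(s)-S(s)$ almost surely, and $\E W(s)=s$. The processes $D$ and $S$ are independent, and their means are $1$-Lipschitz in $s$.

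For a buyer $i$, let $A_i$ be the $m$th smallest position of the other traders. She wins exactly when $\rho_i<A_i$. Put
\begin{gather*}
G(s)=P(T>s)=P\big(S(s)>D(s)\big),\qquad G_i(s)=P(A_i>s)=P\big(S(s)>D_{-i}(s)\big),\\
\pi_i(s)=P\big(W_{-i}(s)=m-1\big).
\end{gather*}
At position $s$, she wins with probability $G_i(s)\ge G(s)$, and she is the lowest winner with probability $\pi_i(s)$. Since $T$ is atomless, $G(T)>0$ almost surely.

\paragraph{Reflection.} Negate all values, bids and priorities, exchange the roles of buyers and sellers, and replace $k$ by $1-k$. This gives an equilibrium of another double auction with the same trades and payoffs. Winners become losers, and position $s$ becomes $N-s$. Below we use only that $q$ is nonincreasing and satisfies \eqref{eq:uniform}, so we may take $s\mapsto-q(N-s)$ in the reflected market. Each statement about buyers therefore has a mirror image for sellers.

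\paragraph{The loss at a reference price.} The set of winners and the first-best set both have $m$ members. Subtracting a common number from all values shows that, for any random $z$,
\begin{equation}\label{eq:loss}
\OPT-\GFT\le\E\sum_{i\text{ loses}}(v_i-z)^++\E\sum_{i\text{ wins}}(z-v_i)^+ .
\end{equation}
Reflection exchanges the two terms.

\subsection{What a bid reveals}

\begin{lemma}\label{lem:rp}
Let $i$ be a buyer. For almost every realization $(v,\rho)$ of $(v_i,\rho_i)$, and all $s\in(0,\rho)$,
\[
\big(v-q(s)\big)^+\,P(s<A_i<\rho)\le k\,\big(q(s)-q(\rho)\big)\,\pi_i(\rho).
\]
\end{lemma}

\begin{proof}
Let $x=q(A_i)$ and $y$ be the $m$th and $(m-1)$th highest bids of the others, with $y=\infty$ if $m=1$. The others include all $m$ sellers, so $x\ge\min_{j\in\cS}v_j$. If $i$ wins with bid $b$, she pays $(1-k)x+k\min(b,y)\le b$. Let $V(v)$ be the supremum of her expected payoff over all bids when her value is $v$, and let
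\[
U(v,s)=\E\Big[\big(v-(1-k)x-k\min(q(s),y)\big)\ind\{s<A_i\}\Big].
\]
Suppose that $q(s)\le v$. The bid $q(s)+\epsilon$ wins whenever $s<A_i$, at a price at most $\epsilon$ above the one in this formula. Any other win gives a payoff of at least $-\epsilon$. Letting $\epsilon\downarrow0$ gives $U(v,s)\le V(v)$.

In particular $U(v_i,\rho_i)\le V(v_i)$, because $b_i\le v_i$. The equilibrium condition says that $\E[U(v_i,\rho_i)\mid v_i,b_i]=V(v_i)$. Hence $U(v_i,\rho_i)=V(v_i)$ almost surely.

Fix such a realization $(v,\rho)$, and let $s<\rho$. The claim is trivial if $q(s)>v$. Otherwise $U(v,s)\le U(v,\rho)$. Moving from $\rho$ to $s$ gains at least $v-q(s)$ on $\{s<A_i<\rho\}$. On $\{\rho<A_i\}$ it raises the price by at most $k(q(s)-q(\rho))$, and it does so only if $y>q(\rho)$. Together, $\rho<A_i$ and $y>q(\rho)$ force $W_{-i}(\rho)=m-1$. The claim follows.
\end{proof}

Call buyer $i$ \emph{active} if $G_i(\rho_i)>0$, and \emph{idle} otherwise.

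\begin{lemma}\label{lem:shade}
Let $i$ be a buyer. For almost every realization $(v,\rho)$ of $(v_i,\rho_i)$, the following hold.
\begin{enumerate}
\item[(a)] If she is idle, then $v\le q(s)$ for every $s$ with $G(s)>0$.
\item[(b)] If she is active and $\rho>2$, then
\[
\big(v-q(\rho)\big)\,P(A_i<\rho)\le(1+\gamma k)\big(q(\rho-2)-q(\rho)\big).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(a) We have $G_i(s)>0=G_i(\rho)$. Thus $s<\rho$, $P(s<A_i<\rho)>0$ and $\pi_i(\rho)=0$. Apply Lemma~\ref{lem:rp}.

(b) The support of $W_{-i}(\rho)$ is an interval of integers. It contains a number less than $m$, since she is active. If $\pi_i(\rho)=0$, it follows that $P(A_i<\rho)=0$, and there is nothing to prove.

Suppose that $\pi_i(\rho)>0$. By \eqref{eq:uniform}, $\E W_{-i}(\rho)-\E W_{-i}(\rho-2)\ge1$. Lemma~\ref{lem:pb}(b), with $l=m-1$, gives
\[
P(\rho-2<A_i<\rho)\ge\gamma^{-1}\,\pi_i(\rho)\,P(A_i<\rho).
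\]
Substitute this into Lemma~\ref{lem:rp} with $s=\rho-2$, and cancel $\pi_i(\rho)$:
\[
\big(v-q(\rho-2)\big)^+P(A_i<\rho)\le\gamma k\big(q(\rho-2)-q(\rho)\big).
\]
Now write $v-q(\rho)=(v-q(\rho-2))+(q(\rho-2)-q(\rho))$.
\end{proof}

\begin{lemma}\label{lem:open}
Suppose that $P(Q\ge1)>0$. Then either $\GFT=\OPT$, or both $P(T>m)>0$ and $P(T'<m)>0$.
\end{lemma}

\begin{proof}
The count $W(m)$ has mean $m$. If it is not almost surely constant, then $P(W(m)<m)>0$ and $P(W(m)>m)>0$, which is the second alternative.

Suppose that $W(m)=m$ almost surely. By independence, each indicator $\ind\{\rho_i<m\}$ is then almost surely constant, so the set of winners is fixed. Since there is trade, some buyer always buys and some seller always sells. Winners bid at least the left limit $q(m-)$, and losers bid at most the right limit $q(m+)$.

Suppose that $q(m-)>q(m+)$. By bidding the midpoint, that buyer would still buy, would lower $H$, and would leave $L$ unchanged. This is profitable if $k>0$. The same bid is profitable for that seller if $k<1$. Hence $q$ is continuous at $m$.

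Every losing buyer is idle. Also $G(s)>0$ for every $s<m$, because $\E W(s)<m$. By Lemma~\ref{lem:shade}(a), losing buyers have values at most $q(m)$. So do losing sellers, whose values are at most their bids. By reflection, all winners have values at least $q(m)$. Now \eqref{eq:loss} gives $\GFT=\OPT$.
\end{proof}

\subsection{The relative loss}

Let $R=\E D(m)=\E S(m)$. We first prove a bound in terms of $R$.

\begin{proposition}\label{prop:R}
If $R>0$, then $\OPT-\GFT\le(50/R)\,\OPT$.
\end{proposition}

\begin{proof}
Since $\GFT\ge0$, we may assume that $R>50$. With positive probability $D(m)\ge1$ and $S(m)\ge1$. A buyer then outranks a seller, so there is trade. By Lemma~\ref{lem:open}, we may assume that $G(m)>0$, and likewise in the reflected market. Let $z_0=q(m)$, and define
\[
\Gamma_B=\E\sum_{i\in\cB}(v_i-z_0)\ind\{\rho_i<m\},\qquad
\Gamma_S=\E\sum_{j\in\cS}(z_0-v_j)\ind\{\rho_j>m\},\qquad
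\Gamma=\Gamma_B+\Gamma_S .
\]
All summands are nonnegative. We will show that $\Gamma\le\frac65\OPT$ and that $\OPT-\GFT\le41\,\Gamma/R$. The proposition follows, as $41\cdot\frac65<50$.

\emph{Step 1: comparing $\Gamma$ with the first best.} Consider the allocation in which the buyers counted by $D(m)$ and the sellers counted by $S(m)$ trade $\min(D(m),S(m))$ units, with the longer side rationed uniformly at random. Its gain is the sum of $v_i-z_0$ over the buyers served and of $z_0-v_j$ over the sellers served.

Condition on $(v_i,\rho_i)$ for a buyer with $\rho_i<m$, and write $a=1+D_{-i}(m)$. She is left unserved with probability $\E[(a-S(m))^+/a]$. Considering $a\le R$ and $a>R$ separately gives
\[
\frac{(a-S(m))^+}{a}\le\frac{(a-R)^++(R-S(m))^+}{R}.
\]
We have $a\le1+D(m)$. By \eqref{eq:mad} in Appendix~\ref{app:pb}, the right-hand side has mean at most $(1+\sqrt R)/R<1/6$. The same holds for sellers. Hence $\OPT\ge\frac56\Gamma$.

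\emph{Step 2: the reference price.} By continuity, choose $s_1<m<s_2<s_3$ with
\[
\E D(s_1)=\E S(s_2)=\frac{2R}{3},\qquad \E S(s_3)=\frac R3 .
\]
Let
\[
T^*=\med(T,m,T'),\qquad \bar T=\med(s_1,T^*,s_2),\qquad z=q(\bar T).
\]
This choice of $z$ is preserved by reflection. It satisfies
\begin{equation}\label{eq:Tbar}
\bar T\le\max(s_1,T'),\qquad \bar T\le\max(m,T).
\end{equation}
The second inequality gives $G(\bar T)>0$ almost surely. We bound the first term of \eqref{eq:loss} by splitting the losers into three groups.

\emph{Step 3: losing sellers, and losing buyers with $\rho_i<s_1$.} If $T'\ge s_1$, there are no such buyers, and every losing seller has $v_j\le q(T')\le z$. The group then contributes nothing.

If $T'<s_1$, then $z=q(s_1)\ge z_0$. Pair each losing seller with a distinct winning buyer. That buyer has position less than $s_1$, and her value is at least the seller's. The contribution of the group is therefore at most
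\[
\sum_{i\in\cB}(v_i-z_0)\ind\{\rho_i<s_1\}\ind\{T'<s_1\}
=\sum_{i\in\cB}(v_i-z_0)\ind\{\rho_i<s_1\}\ind\{W_{-i}(s_1)\ge m\}.
\]
By independence, its mean is at most $\Gamma_B\,P(W(s_1)\ge m)$. Let $h=m-s_1$. The Lipschitz property gives $h\ge R/3$, and
\[
\Var W(s_1)\le\E D(s_1)+\E S(s_1)=\frac{4R}{3}+h\le5h .
\]
By Chebyshev's inequality, $P(W(s_1)\ge m)\le5/h\le15/R$. This group contributes at most $15\,\Gamma_B/R$ in expectation.

\emph{Step 4: losing buyers with $s_1\le\rho_i\le s_3$.} Idle buyers contribute nothing, by Lemma~\ref{lem:shade}(a) with $s=\bar T$. For the others, \eqref{eq:Tbar} gives $\bar T\le\rho_i$, so $(v_i-z)^+\le v_i-q(\rho_i)$. Note that $s_1\ge\E D(s_1)>2$. By independence, Lemma~\ref{lem:shade}(b) and \eqref{eq:uniform}, the expected contribution is at most
\[
(1+\gamma k)\int_{s_1}^{s_3}\big(q(s-2)-q(s)\big)\,ds\le2(1+\gamma k)\big(q(s_1-2)-q(s_3)\big).
\]
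The buyers counted by $D(s_1-2)$ have values at least $q(s_1-2)$, and their expected number is at least $2R/3-2\ge R/3$. The sellers counted by $S(s_3)$ have values at most $q(s_3)$, and their expected number is $R/3$. Hence
\[
q(s_1-2)-z_0\le\frac{3\Gamma_B}{R},\qquad z_0-q(s_3)\le\frac{3\Gamma_S}{R}.
\]
This group contributes at most $6(1+\gamma k)\,\Gamma/R$ in expectation.

\emph{Step 5: losing buyers with $\rho_i>s_3$.} Let $I=\{s\in[m,s_2]:G(s)>0\}$, which contains $m$. Fix $s\in I$. The probability $G(s)$ may be arbitrarily small, so we need estimates in which it cancels.

Let $\lambda=2R/3$, so that $\lambda-\frac12\sqrt\lambda\ge3R/5$. Each of $S(s)$, $D(s)$ and $D_{-i}(s)$ has mean at least $\lambda$. For $t\ge s$, we have $G(t)\le P(S(t)>D(s))$, and similarly for $G_i$. Lemma~\ref{lem:pb}(c), with $X=S(t)$ and $Y=S(s)$, therefore gives
\begin{equation}\label{eq:tail}
G(t)\le\frac{5\,\E S(t)}{3R}\,G(s),\qquad G_i(t)\le\frac{5\,\E S(t)}{3R}\,G_i(s),\qquad t\ge s .
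\end{equation}
For $\rho>s_3$, the second inequality gives $G_i(\rho)\le\frac59G_i(s)$. Thus $P(s<A_i<\rho)\ge\frac49G(s)$.

Now apply Lemma~\ref{lem:rp} and sum over buyers. Given $\rho_i$, the number $\pi_i(\rho_i)$ is the probability of $\{T=\rho_i\}$, and these events are disjoint across buyers. With $\varphi(t)=(q(s)-q(t))\ind\{t>s\}$, we obtain
\[
\frac49\,G(s)\;\E\sum_{i\in\cB}\big(v_i-q(s)\big)^+\ind\{\rho_i>s_3\}
\le\sum_{i\in\cB}\E\big[\varphi(\rho_i)\pi_i(\rho_i)\big]\le\E\varphi(T).
\]
The function $\varphi$ is nonnegative and nondecreasing, and it vanishes up to $s$. Positions are atomless, so integrating the first inequality of \eqref{eq:tail} over the level sets of $\varphi$ gives
\[
\E\varphi(T)\le\frac{5\,G(s)}{3R}\sum_{j\in\cS}\E\varphi(\rho_j)\le\frac{5\,G(s)}{3R}\,\Gamma_S .
\]
The last step uses $s\ge m$, $q(s)\le z_0$ and $q(\rho_j)\ge v_j$. Cancelling $G(s)$,
\[
\E\sum_{i\in\cB}\big(v_i-q(s)\big)^+\ind\{\rho_i>s_3\}\le\frac{15\,\Gamma_S}{4R}.
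\]
By monotone convergence, the same bound holds with $z_*=\inf_{s\in I}q(s)$ in place of $q(s)$. Almost surely $\max(m,\bar T)\in I$, so $z\ge z_*$. This group contributes at most $15\,\Gamma_S/(4R)$ in expectation.

\emph{Step 6: conclusion.} The first term of \eqref{eq:loss} is at most
\[
\frac1R\Big(15\,\Gamma_B+6(1+\gamma k)\,\Gamma+\frac{15}{4}\,\Gamma_S\Big).
\]
By reflection, the second term obeys the same bound with $\Gamma_B$ and $\Gamma_S$ exchanged and $k$ replaced by $1-k$. The sum is at most $\big(15+6(2+\gamma)+\frac{15}4\big)\Gamma/R\le41\,\Gamma/R$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
If $T<m$, every trading buyer is counted by $D(m)$. If $T>m$, every trading seller is counted by $S(m)$. Hence
\begin{equation}\label{eq:Q}
Q\le\max\big(D(m),S(m)\big),
\end{equation}
and $r\le R+\frac12\E|D(m)-S(m)|\le R+\sqrt{R/2}$. The theorem is trivial for $r\le55$. If $r>55$, this inequality gives $R>50$ and then $r\le1.1R$. Apply Proposition~\ref{prop:R}.
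\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:conf}]
If $R=0$, then $Q=0$ by \eqref{eq:Q}. Otherwise, for $a>R$, the Chernoff bound gives
\[
P\big(D(m)\ge a\big)\le\exp\big(-a\log(a/R)+a-R\big)\le\exp\big(-(\sqrt a-\sqrt R)^2\big),
\]
where we used $\log(a/R)\ge2(1-\sqrt{R/a})$. The same holds for $S(m)$. By \eqref{eq:Q}, with probability at least $1-\alpha$ we have $\sqrt R\ge\sqrt Q-\sqrt{\log(2/\alpha)}$. Apply Proposition~\ref{prop:R}.
\end{proof}

\subsection{The total loss and the example}

\begin{proof}[Proof of Theorem~\ref{thm:additive}]
By Lemma~\ref{lem:open}, we may assume that $G(m)>0$, and likewise in the reflected market. Use \eqref{eq:loss} with $z=q(T^*)$, where $T^*=\med(T,m,T')$. Then $L\le z\le H$. Since $T^*\le\max(m,T)$, we have $G(T^*)>0$ almost surely. Losing sellers contribute nothing to the first term, and neither do idle buyers, by Lemma~\ref{lem:shade}(a). An active losing buyer contributes at most $v_i-q(\rho_i)$.

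Let $\bar q(s)=\med(0,q(s),1)$ for $s>0$, and $\bar q(s)=1$ for $s\le0$. Consider an active buyer with value $v$ and position $\rho$. With positive probability she outranks a seller, so $0\le q(\rho)\le v\le1$. We claim that
\[
\big(v-q(\rho)\big)P(A_i<\rho)\le(1+\gamma k)\big(\bar q(\rho-2)-\bar q(\rho)\big).
\]
If $\bar q(\rho-2)=1$, this follows from $v\le1$. Otherwise it is Lemma~\ref{lem:shade}(b). By \eqref{eq:uniform}, the first term of \eqref{eq:loss} is at most
\[
(1+\gamma k)\int_0^N\big(\bar q(s-2)-\bar q(s)\big)\,ds\le2(1+\gamma k).
\]
Reflect the market and add $1$ to all values and bids, which returns the values to $[0,1]$. This bounds the second term by $2(1+\gamma(1-k))$. The total is $4+2\gamma$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
No buyer bids above her value, and no seller bids below hers. If the marginal buyer has value $v$ and bids $t\in[0,1]$, her expected payoff is
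\[
\int_0^t\big(v-kt-(1-k)w\big)\,dw=vt-\frac{(1+k)t^2}{2}.
\]
This is maximized at $t=v/(1+k)=u$. Bids outside $[0,1]$ do no better than the nearest endpoint.

A buyer with value $2$ gets the same positive payoff from every bid $t\ge1$, and gets zero from $t\le0$. Suppose that she bids $t\in(0,1)$. With probability $(1-t)^2$, both $u$ and $w$ exceed $t$, and she forfeits a payoff of at least $1$. When $t$ lies between $u$ and $w$, she saves $k(\max(u,w)-t)$. The expected saving is $kt(1-t)^2\le(1-t)^2$, so the deviation is not profitable. The sellers' conditions follow by the reflection $t\mapsto1-t$, $k\mapsto1-k$.

The volume is $\ell+\ind\{u>w\}$, so $r=\ell+1/2$. The marginal buyer's value minus the marginal seller's value equals
\[
ku+(1-k)(1-w)-(w-u).
\]
The positive part of this quantity is lost whenever $w>u$. The difference $w-u$ has density $1-x$ at $x\in(0,1)$. Given $w-u=x$, both $u$ and $1-w$ have mean $(1-x)/2$. By Jensen's inequality,
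\[
\OPT-\GFT\ge\int_0^{1/3}\frac{1-3x}{2}\,(1-x)\,dx=\frac{2}{27}.
\]
All values lie in $[-1,2]$, so $\OPT\le3(\ell+1)\le4r$. Hence $\OPT/(54r)\le2/27$.
\end{proof}

\section{Sums of Independent Bernoulli Variables}\label{app:pb}

Call $X$ a \emph{Bernoulli sum} if it is a finite sum of independent Bernoulli variables. Write $X\preceq Y$ if two such sums have the same number of terms and each success probability of $X$ is at most the corresponding one of $Y$.

We use two classical facts, both reviewed by \citet{p97}. First, the mass function of a Bernoulli sum is log-concave, and its support is an interval of integers. Second, it has a mode at distance less than one from its mean \citep{d64}. The mass function is therefore nondecreasing on the integers that do not exceed $\E X$. Also, $\Var X\le\E X$ gives
\begin{equation}\label{eq:mad}
\E(X-\E X)^+=\E(\E X-X)^+\le\tfrac12\sqrt{\E X}.
\end{equation}
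Part (a) below is the standard hazard rate ordering of Bernoulli sums. We include its proof for completeness.

\begin{lemma}\label{lem:pb}
Let $X\preceq Y$ be Bernoulli sums, and let $l\ge0$ be an integer.
\begin{enumerate}
\item[(a)] $P(X=l)\,P(Y\ge l)\ge P(Y=l)\,P(X\ge l)$. Moreover, for integers $0\le j\le l$,
\[
P(X>l)\,P(Y>j)\le P(X>j)\,P(Y>l).
\]
\item[(b)] If $\E Y-\E X\ge1$, then $P(Y>l)-P(X>l)\ge(1-e^{-1})\,P(Y=l)\,P(Y>l)$.
\item[(c)] Let $Z$ be a Bernoulli sum independent of $(X,Y)$. If $\E Y\ge\lambda$ and $\E Z\ge\lambda$ for some $\lambda>0$, then
\[
\big(\lambda-\tfrac12\sqrt\lambda\big)\,P(X>Z)\le\E X\cdot P(Y>Z).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(a) By continuity, assume that all success probabilities lie in $(0,1)$. We may also assume that $l$ is at most the number of terms. Single out one term, with success probability $\theta$. Let $f$ be the mass function of the sum of the others, and let $F(l)=\sum_{j\ge l}f(j)$. The hazard rate of the full sum at $l$ is
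\[
\frac{(1-\theta)f(l)+\theta f(l-1)}{(1-\theta)F(l)+\theta F(l-1)}.
\]
Log-concavity gives $f(l-1)f(j)\le f(l)f(j-1)$ for $j\ge l$. Summing over $j$ gives $f(l-1)F(l)\le f(l)F(l-1)$, so the hazard rate is nonincreasing in $\theta$. Changing one term at a time proves the first claim. That claim says that $P(X\ge l)/P(Y\ge l)$ is nonincreasing in $l$, which gives the second.

(b) Pass from $Y$ to $X$ by lowering one success probability at a time. Consider a step that lowers one term of the current sum $Y'$ by $\delta$. Let $Y''$ be the sum of the other terms, padded with a zero term so that $Y''\preceq Y$. The step lowers $P(Y'>l)$ by $\delta P(Y''=l)$. By (a),
\[
P(Y''=l)\ge P(Y=l)\,P(Y''\ge l)\ge P(Y=l)\,P(Y'>l).
\]
Writing $\pi=P(Y=l)$, the step thus multiplies the tail probability by at most $1-\delta\pi\le e^{-\delta\pi}$. The numbers $\delta$ add up to at least one, so $P(X>l)\le e^{-\pi}P(Y>l)$. Finally, $1-e^{-\pi}\ge(1-e^{-1})\pi$ for $\pi\in[0,1]$.

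(c) Let $a_l=P(X>l)$, $c_l=P(Y>l)$, $u_l=P(Z=l)$ and $h=\lceil\lambda\rceil$. With all indices nonnegative,
\[
P(Y>Z)\sum_{j<h}a_j-P(X>Z)\sum_{j<h}c_j=\sum_{l}\sum_{j<h}u_l\,(c_la_j-a_lc_j).
\]
By (a), the bracket is nonnegative when $l\ge j$. This covers all terms with $l\ge h$. The remaining terms combine to
\[
\sum_{j<l<h}(u_l-u_j)(c_la_j-a_lc_j).
\]
Here $u_l\ge u_j$, because $h-1<\lambda\le\E Z$. The whole expression is therefore nonnegative, and
\[
P(X>Z)\;\E\min(Y,h)\le P(Y>Z)\;\E X .
\]
Scale down the success probabilities of $Y$ to obtain a Bernoulli sum $\tilde Y$ with mean $\lambda$. By \eqref{eq:mad}, $\E\min(Y,h)\ge\E\min(\tilde Y,\lambda)\ge\lambda-\frac12\sqrt\lambda$.
\end{proof}

\end{document}
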